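\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rg}{\overline{\mathfrak g}}
\newcommand{\jj}{\mathsf j}
\newcommand{\ww}{\mathsf w}
\newcommand{\bi}{\bar\iota}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
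\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\title{The third Betti number of hyper-Kähler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact hyper-Kähler manifold of arbitrary dimension has $b_3\le 8$ if $b_2\ge 6$, and $b_3=0$ if $b_2\ge 8$. Generalized Kummer varieties show that the number $8$ is optimal in both statements. This settles the conjecture of Green--Kim--Laza--Robles on the Looijenga--Lunts--Verbitsky decomposition in degree three, with no hypothesis on the deformation type. The proof regards classes of type $(2,1)$ as first-order deformations of the tangent bundle and computes their Yoneda squares.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

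\section{Introduction}

By a \emph{hyper-Kähler manifold} we mean a simply connected compact Kähler manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by a symplectic form. Write $\dim X=2n$ and $r=\lfloor b_2(X)/2\rfloor$. The Looijenga--Lunts--Verbitsky (LLV) Lie algebra $\fg\simeq\mathfrak{so}(b_2(X)+2,\C)$ acts on the cohomology of $X$, and gives a decomposition
\[
H^\bullet(X,\C)=\bigoplus_\mu V_\mu^{\oplus m_\mu}
\]
into irreducible modules with highest weights $\mu=(\mu_0,\dots,\mu_r)$.

For a hyper-Kähler variety over a $p$-adic field with $b_2\ge4$, Ito--Ito--Koshikawa--Takamatsu--Zou \cite{IIKTZ} proved that the $p$-adic monodromy operator belongs to the LLV Lie algebra. The $\ell$-adic counterpart is now known as well \cite{TZ,IZ}. Thus the monodromy in degree two determines the monodromy in all degrees, provided that one knows the weights $\mu$. For an unknown deformation type, this leaves the following question.

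\begin{prob}\label{prob}
Which highest weights occur in the cohomology of a hyper-Kähler manifold, and with which multiplicities?
\end{prob}

Everything in degrees at most two lies in the Verbitsky component $V_{(n)}$, so Problem~\ref{prob} begins in degree three. This is the degree treated in the present paper.

\subsection{The conjecture of Green--Kim--Laza--Robles}

The expected restriction on the weights is the following.

\begin{conj}[Green--Kim--Laza--Robles \cite{GKLR}]\label{conj}
If $V_\mu$ occurs in the cohomology of a hyper-Kähler manifold of dimension $2n$, then
\[
\mu_0+\dots+\mu_{r-1}+|\mu_r|\le n.
\]
\end{conj}

It implies Nagai's conjecture on nilpotency indices of monodromy operators, as well as the $p$-adic analogue; see \cite[Theorem 5.2]{GKLR} and \cite[Section 7]{IIKTZ}. Here is the earlier work closest to ours.
\begin{itemize}
\item Conjecture~\ref{conj} is checked in \cite{GKLR} for the four known deformation types. Kim--Laza \cite{KL} showed that it would imply $b_2\le 2k+1$ whenever $b_k\ne0$ for an odd integer $k$.
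\item In dimension four, Guan \cite{Guan} proved that $b_3=0$ if $b_2\ge8$, and that $b_3\in\{0,8\}$ if $b_2=7$. His argument relies on relations between Betti numbers and Chern numbers that are special to this dimension.
\item In any dimension, $H^3$ is a sum of spin representations of $\mathfrak{so}(H^2)$; see Soldatenkov \cite{Sol} and Voisin \cite{Voisin}. This gives a \emph{lower} bound for $b_3$, exponential in $b_2$, when $b_3\neq 0$.
\item For $b_2\ge5$, there are finitely many deformation types in each dimension \cite[Corollary 1.3]{EM}. Moreover, $b_2\le23$ for $n=3$ by Fu--Wang--Wang--Zheng \cite{FWWZ}, who also restrict the other Betti numbers of sixfolds, and $b_2\le23$ for $n\ge10$ by Fu--Wang--Zheng \cite{FWZ}.
\end{itemize}

Our main result bounds $b_3$ from above, independently of the dimension.

\begin{thm}\label{main}
Let $X$ be a hyper-Kähler manifold with $b_2(X)\ge6$ and $b_3(X)\ne0$. Then
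\[
(b_2(X),b_3(X))\in\{(6,4),\ (6,8),\ (7,8)\}.
\]
In particular, $b_3\le8$ for every hyper-Kähler manifold with $b_2\ge6$, and $b_3=0$ for every hyper-Kähler manifold with $b_2\ge8$.
\end{thm}

Generalized Kummer varieties realize the pair $(7,8)$ for every $n\ge2$. The theorem makes the bound of Kim--Laza unconditional for $k=3$, and it has the following consequences.

\begin{cor}\label{corGKLR}
For every hyper-Kähler manifold $X$, the inequality of Conjecture~\ref{conj} holds for all the components $V_\mu$ that meet $H^{\le3}(X,\C)$.
\end{cor}

For a hyper-Kähler variety over a finite extension of $\Q_p$, denote by $N_{\ell,i}$ the monodromy operator in degree $i$, taken on Fontaine's module $D_{\mathrm{pst}}$ when $\ell=p$. Following \cite{IIKTZ}, the reduction is of Type I, II or III according as the nilpotency index of $N_{\ell,2}$ is $0$, $1$ or $2$.

\begin{cor}\label{corMon}
Let $X$ be a hyper-Kähler variety over a finite extension of $\Q_p$, with $b_2(X)\ge7$ and $b_3(X)\ne0$. Then $b_2(X)=7$ and $b_3(X)=8$. For every prime $\ell$, including $\ell=p$, the Jordan type of $N_{\ell,3}$ is $(1^8)$, $(2^2,1^4)$ or $(2^4)$ for reduction of Type I, II or III respectively.
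\end{cor}

\subsection{General remarks on the proof}

The symplectic form makes $\Omega^2_X$ a direct summand of $\End T_X$. A class $u\in H^{2,1}(X)$ therefore has a Yoneda square $u^2$, which lies in $H^2(X,\Sym^2T_X)$. This group is not part of the singular cohomology, but it carries a definite Hermitian form, because the holonomy of $X$ is $\Sp(n)$.

If $b_2(X)\ge6$, we can choose a subalgebra $\mathfrak{so}(4)\subset\mathfrak{so}(H^{1,1})$, under which $H^{2,1}(X)$ splits into half-spin representations of dimension two. Suppose that $u$ lies in one of them that is stable under quaternionic conjugation. We use the LLV symmetry to compute the norm of $u^2$. Unknown classes in $H^4(X)$ enter the calculation, but their contributions cancel (Proposition~\ref{quartic}). The resulting norm is so small that $u^2$ must be a multiple of the product of two explicit classes in $H^1(X,T_X)$. If a half-spin representation occurred twice, we would then find a non-zero half-spinor with square zero. A second application of definiteness excludes this.

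The Hodge theory that we need is due to Verbitsky \cite{VerHB}. Contracting classes of tensor bundles with the symplectic form is the method of Rozansky--Witten theory \cite{Kap,HS}. It was combined with the Hodge--Riemann relations to bound $b_2$ by Guan \cite{Guan}, Beckmann--Song \cite{BS} and Sawon \cite{Saw}. Their arguments concern the curvature class, whereas ours concerns $H^{2,1}(X)$. We do not use Lagrangian fibrations or the Torelli theorem.

\begin{rem}
We do not prove Conjecture~\ref{conj} in degrees greater than three, and so we do not obtain Nagai's conjecture or its arithmetic analogues in Type II. Our method gives no upper bound for $b_3$ when $b_2\le5$. We do not claim that the pairs $(6,4)$ and $(6,8)$ occur.
\end{rem}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} sets up the cohomology of tensor bundles and its positivity properties. Section~\ref{sec:LLV} relates it to the LLV Lie algebra. The main calculation is carried out in Section~\ref{sec:square}, and the results stated above are deduced in Section~\ref{sec:main}.

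\section{Preliminaries}\label{sec:prelim}

From now on $X$ is a hyper-Kähler manifold of dimension $2n$. Since K3 surfaces have $b_3=0$, we assume $n\ge2$. Fix a hyper-Kähler metric with complex structures $I,J,K$, where $I$ is the given one, and put $\sigma=\omega_J+\sqrt{-1}\,\omega_K$. By \cite{Beau}, the holonomy group is $\Sp(n)$, holomorphic tensor fields are parallel, and
\[
H^\bullet(X,\cO_X)=\C[s]/(s^{n+1}),\qquad s=\pm[\bar\sigma].
\]
The sign of $s$ will be fixed at the end of this section. We write $T$ for the holomorphic tangent bundle and omit $X$ from the notation for sheaf cohomology.

\subsection{Cohomology of tensor bundles}

We have $\End T=\cE^+\oplus\cE^-$, where $\cE^\pm$ consists of the endomorphisms $\xi$ with $\sigma(\xi t,t')=\pm\sigma(t,\xi t')$. Thus $\cE^+\simeq\Omega^2_X$ and $\cE^-\simeq\Sym^2T$.

Locally, a Dolbeault form with values in $T$ or $\End T$ is a sum of terms $a\otimes t$ or $a\otimes\xi$, with $a$ a scalar form. In every product, the scalar forms are multiplied in the order in which they are written. This makes $H^\bullet(\End T)$ an algebra and $H^\bullet(T)$ a module over it. The trace and the form $\sigma$ give maps
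\[
\tr\colon H^\bullet(\End T)\to H^\bullet(\cO_X),\qquad
\la\ ,\ \ra\colon H^\bullet(T)\times H^\bullet(T)\to H^\bullet(\cO_X).
\]
For homogeneous classes $z,z'\in H^\bullet(T)$ and $y,y'\in H^\bullet(\End T)$, the sign rules are
\begin{equation}\label{signs}
\begin{gathered}
\la z,z'\ra=-(-1)^{|z||z'|}\la z',z\ra,\qquad
\tr(yy')=(-1)^{|y||y'|}\tr(y'y),\\
\la yz,z'\ra=\pm(-1)^{|y||z|}\la z,yz'\ra\quad\text{if } y\in H^\bullet(\cE^\pm).
\end{gathered}
\end{equation}
We put
\[
V=H^1(T),\qquad U=H^1(\cE^+),\qquad U'=H^2(T),\qquad m=\dim V=b_2(X)-2.
\]
The formula $\la\alpha,\beta\ra=(\alpha,\beta)s$ defines a symmetric bilinear form on $V$. If $u,u'\in U$, then $\tr u=0$ because $H^1(\cO_X)=0$. Moreover $uu'\mp u'u\in H^2(\cE^\pm)$, because $1$-forms anticommute. In particular $u^2\in H^2(\cE^-)$.

For $\alpha,\beta\in V$, let $E_{\alpha\beta}\in H^2(\End T)$ be the image of $\alpha\otimes\beta$ under $t\otimes t'\mapsto\sigma(t',\cdot)\,t$. Then $E_{\alpha\beta}\pm E_{\beta\alpha}\in H^2(\cE^\pm)$, and
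\begin{equation}\label{rankone}
E_{\alpha\beta}\,z=\alpha\la\beta,z\ra,\qquad \tr(yE_{\alpha\beta})=-\la y\alpha,\beta\ra.
\end{equation}
We write $\alpha\wedge\beta=E_{\alpha\beta}-E_{\beta\alpha}$. For a subspace $B\subset V$, we denote by $B\wedge B\subset H^2(\cE^-)$ the span of the classes $\alpha\wedge\beta$ with $\alpha,\beta\in B$.

\subsection{Differential forms and traces}

To $t\in T$ and $\xi\in\cE^+$ we attach the forms $\hat t=\sigma(t,\cdot)$ and $\hat\xi=\sigma(\xi\,\cdot,\cdot)$. We extend this by $a\otimes t\mapsto a\wedge\hat t$ and $a\otimes\xi\mapsto a\wedge\hat\xi$. In this way $V$, $U$ and $U'$ are identified with $H^{1,1}(X)$, $H^{2,1}(X)$ and $H^{1,2}(X)$. Hence
\[
H^3(X,\C)=U\oplus U',\qquad b_3(X)=2\dim U.
\]
A product of classes with hats always means the cup product in $H^\bullet(X,\C)$. For $f\in H^\bullet(\Omega_X^{2j})$ with $j\le n$, define $[f]\in H^\bullet(\cO_X)$ by
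\[
f\,\frac{\sigma^{n-j}}{(n-j)!}=[f]\,\frac{\sigma^n}{n!}.
\]

\begin{lem}\label{pfaffian}
Let $y,y'\in H^\bullet(\cE^+)$ and $z,z'\in H^\bullet(T)$ be homogeneous.
\begin{enumerate}
\item We have $[\hat y]=\frac12\tr y$ and $[\hat z\hat z']=(-1)^{|z'|}\la z,z'\ra$.
\item If $\tr y=0$, then $[\hat y\hat y']=-\frac12\tr(yy')$ and $[\hat y\hat z\hat z']=-(-1)^{|z'|}\la yz,z'\ra$.
\item If $n\ge3$, $\tr y=0$ and $u,u'\in U$, then $[\hat y\hat u\hat u']=\frac12\tr\bigl(y(uu'-u'u)\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a small element $\xi$ of a fibre of $\cE^+$, the Pfaffian formula reads
\[
(\sigma+\hat\xi)^n=\det(1+\xi)^{1/2}\sigma^n
=\exp\bigl(\tfrac12\tr\xi-\tfrac14\tr\xi^2+\tfrac16\tr\xi^3-\cdots\bigr)\sigma^n.
\]
Polarizing the terms of degrees one, two and three gives the formulas that involve only endomorphisms. The terms with a factor $\tr y$, $\tr u$ or $\tr u'$ vanish in cohomology.

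For vectors $t,t'$, we have $\hat t\wedge\hat t'=\hat\xi$ with $\xi=\sigma(t,\cdot)t'-\sigma(t',\cdot)t$, and $\tr(\eta\xi)=2\sigma(\eta t,t')$ for $\eta\in\cE^+$. This gives the other two formulas. The sign $(-1)^{|z'|}$ comes from moving the scalar part of $z'$ past $\hat t$.
\end{proof}

\subsection{Quaternionic conjugation}

Define antilinear bundle maps by $\jj t=J\bar t$ on $T$, by $\jj(\xi)=\jj\circ\xi\circ\jj^{-1}$ on $\End T$, and by $\jj a=J^*\bar a$ on scalar forms of type $(0,\bullet)$. They are parallel and antiunitary. They preserve $\cE^\pm$, fix $\bar\sigma$, and are compatible with products, with $\tr$ and with $\la\ ,\ \ra$. We have $\jj^2=-1$ on $T$ and on $(0,1)$-forms, and $\jj^2=1$ on $\End T$.

The next proposition is a special case of Verbitsky's Hodge theory for hyperholomorphic bundles \cite{VerHB}. We include a proof.

\begin{prop}\label{HR}
The map $\jj$ induces antilinear automorphisms of $H^\bullet(\cO_X)$, $H^\bullet(T)$ and $H^\bullet(\cE^\pm)$, which are compatible with products, with $\tr$ and with $\la\ ,\ \ra$. For non-zero classes $\alpha\in V$, $u\in U$ and $c\in H^2(\cE^-)$, we have
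\[
\la\alpha,\jj\alpha\ra\ne0,\qquad \tr(u\cdot\jj u)\ne0,\qquad \tr(c\cdot\jj c)\ne0.
\]
\end{prop}

\begin{proof}
Let $F$ be one of $\cO_X$, $T$, $\cE^\pm$. Since the metric is Ricci-flat, the Lichnerowicz formula on $\Lambda^{0,\bullet}\otimes F$ is $2\Delta_{\bar\partial}=\nabla^*\nabla+\mathcal R$, where $\mathcal R$ is Clifford multiplication by the curvature of $F$. The Riemann tensor takes values in $\mathfrak{sp}(n)\otimes\mathfrak{sp}(n)$. So, at each point, $\mathcal R$ is a real linear combination of operators $\xi\otimes\xi'$, where $\xi,\xi'\in\mathfrak{sp}(n)$ act naturally on $\Lambda^{0,\bullet}$ and on $F$. Such operators commute with $\jj$ and with $L=\bar\sigma\wedge$. Hence $\Delta_{\bar\partial}$ commutes with $\jj$, $L$ and $L^*$.

We let $\jj$ act on cohomology through harmonic representatives. The product of two classes is represented by the harmonic projection of the product of their harmonic representatives. Since this projection commutes with $\jj$, the first assertion follows.

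Now represent $\alpha$, $u$ and $c$ by harmonic forms. The section $L^*c$ of $\cE^-\simeq\Sym^2T$ is holomorphic, hence parallel. It vanishes, as $\Sp(n)$ has no invariants in $\Sym^2\C^{2n}$. Thus $c$ is a section of $\Lambda^{0,2}_0\otimes\cE^-$, where $\Lambda^{0,2}_0=\ker L^*$.

Consider the sesquilinear form
\[
(a,b)\longmapsto a\wedge\jj b\wedge\bar\sigma^{n-d}/\bar\sigma^n
\]
on $\Lambda^{0,1}$ for $d=1$, and on $\Lambda^{0,2}_0$ for $d=2$. It is non-zero and $\Sp(n)$-invariant, and both representations are irreducible. So it is a non-zero constant multiple of the Hermitian metric. The same holds for $\sigma(t,\jj t')$ on $T$. It follows that $\jj(\xi)=\pm\xi^*$ for $\xi\in\cE^\pm$, so the same also holds for $\tr(\xi\cdot\jj\xi')$ on $\cE^\pm$. Therefore, if we multiply one of the three classes in the statement by $\sigma^n\bar\sigma^{n-d}$ and integrate, we obtain a non-zero multiple of the squared $L^2$-norm of $\alpha$, $u$ or $c$.
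\end{proof}

Note that $\jj^2=1$ on $V$ and $\jj^2=-1$ on $U$. Let $V_\R$ be the real form of $V$ fixed by $\jj$. By Proposition~\ref{HR}, the form $(\ ,\ )$ is real and definite on $V_\R$. We choose the sign of $s$ so that it is positive definite.

\section{The Looijenga--Lunts--Verbitsky Lie algebra}\label{sec:LLV}

This section turns the LLV symmetry into identities between the pairings of Section~\ref{sec:prelim}.

\subsection{Contractions and Weyl elements}

Recall that $\fg\subset\End H^\bullet(X,\C)$ is generated by the operators of multiplication by classes of degree two and by their dual Lefschetz operators. We need the following facts, due to Verbitsky \cite{VerLLV} and Looijenga--Lunts \cite{LL}; see also \cite[Section 2]{GKLR}.

\begin{thm}\label{LLV}
The degree zero part of $\fg$ is $\rg\oplus\C h$, where $h$ acts on $H^i(X,\C)$ by $i-2n$ and $\rg$ has the following properties.
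\begin{enumerate}
\item It acts on $H^\bullet(X,\C)$ by derivations, and trivially on $H^{4n}(X,\C)$.
\item Its action on $H^2(X,\C)$ identifies it with the orthogonal Lie algebra of the Beauville--Bogomolov--Fujiki form.
\item It contains the operator $D$ that acts on $H^{a,b}(X)$ by $b-a$.
\end{enumerate}
\end{thm}

For $\alpha\in V$, let $\iota_\alpha$ be the even derivation of $H^\bullet(X,\C)=\bigoplus H^b(\Omega_X^a)$ given by contraction with $\alpha$. A local term $a\otimes t$ of $\alpha$ acts on forms by $f\mapsto a\wedge(t\,\lrcorner\,f)$. Then
\begin{equation}\label{iota}
\iota_\alpha\sigma=\hat\alpha,\qquad \iota_\alpha s=0,\qquad
\iota_\alpha\hat y=\widehat{y\alpha},\qquad \iota_\alpha\hat z=\la z,\alpha\ra.
\end{equation}

It is well known that $\iota_\alpha\in\rg$. Indeed, up to sign, $\iota_\alpha$ is the commutator of multiplication by $\hat\alpha$ and contraction with $\sigma^{-1}$. The latter operator is proportional to the adjoint $\Lambda_J-\sqrt{-1}\Lambda_K$ of multiplication by $\sigma$, so it lies in $\fg$. Thus $\iota_\alpha$ is an element of $\fg$ of degree zero, and it kills $1$.

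Exchanging $\sigma$ and $s$ while fixing $H^{1,1}(X)$ is an isometry of $H^2(X,\C)$. Conjugating $\iota_\alpha|_{H^2}$ by it, we obtain a unique element $\bi_\alpha\in\rg$ with
\[
\bi_\alpha s=\hat\alpha,\qquad \bi_\alpha\sigma=0,\qquad \bi_\alpha\hat\beta=(\alpha,\beta)\sigma\quad(\beta\in V).
\]
These operators satisfy
\begin{equation}\label{comm}
\iota_\alpha\bi_\alpha-\bi_\alpha\iota_\alpha=\tfrac12(\alpha,\alpha)D,
\end{equation}
because both sides lie in $\rg$ and agree on $H^2(X,\C)$.

\begin{defn}
Let $e\in V$ be a \emph{unit vector}, that is, $(e,e)=1$. By \eqref{comm}, $(\sqrt2\,\iota_e,D,\sqrt2\,\bi_e)$ is an $\mathfrak{sl}_2$-triple. Its \emph{Weyl element} is
\[
\ww_e=\exp(\sqrt2\,\iota_e)\exp(-\sqrt2\,\bi_e)\exp(\sqrt2\,\iota_e).
\]
\end{defn}

This is a ring automorphism of $H^\bullet(X,\C)$. It is the identity on $H^{4n}(X,\C)$ and maps $H^{a,b}(X)$ to $H^{b,a}(X)$. Under the triple, $H^3(X,\C)$ is a sum of standard representations, and $\sigma,\hat e,s$ span an adjoint representation. Hence, for $u\in U$,
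\begin{equation}\label{weyl}
\ww_e\sigma=s,\qquad \ww_es=\sigma,\qquad \ww_e\hat u=\sqrt2\,\widehat{ue},\qquad \ww_e^2\hat u=-\hat u.
\end{equation}

\subsection{Classes of degree three}

For $\alpha\in V$, let $\gamma(\alpha)$ be the operator $\sqrt2(\iota_\alpha+\bi_\alpha)$ on $H^3(X,\C)=U\oplus U'$. Thus $\gamma(\alpha)u=\sqrt2\,u\alpha$ for $u\in U$.

\begin{lem}\label{clifford}
The operators $\gamma(\alpha)$ make $U\oplus U'$ a graded module over the Clifford algebra $\Cl(V)$. If $\alpha\in V_\R$, then $\gamma(\alpha)$ commutes with $\jj$.
\end{lem}

\begin{proof}
Since $H^{3,0}(X)=H^{0,3}(X)=0$, the operator $\bi_\alpha$ kills $U$ and $\iota_\alpha$ kills $U'$. So \eqref{comm} gives $\gamma(\alpha)^2=(\alpha,\alpha)$. Suppose that $\alpha\in V_\R$ is non-zero. Then $\gamma(\alpha)\colon U\to U'$ commutes with $\jj$ by Proposition~\ref{HR}. The map $\gamma(\alpha)\colon U'\to U$ is a real multiple of its inverse, so it also commutes with $\jj$.
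\end{proof}

\begin{lem}\label{twopoint}
For $u,u'\in U$ and $\alpha\in V$, we have
\[
4(n-1)\la u\alpha,u'\alpha\ra=-(\alpha,\alpha)\tr(uu')\,s.
\]
\end{lem}

\begin{proof}
Both sides are quadratic in $\alpha$, so we may assume that $\alpha=e$ is a unit vector. Since $\ww_e$ is trivial in top degree,
\[
\hat u\,\hat u'\,\sigma^{n-2}s^{n-1}=2\,\widehat{ue}\,\widehat{u'e}\,\sigma^{n-1}s^{n-2}.
\]
By Lemma~\ref{pfaffian}, this says that
\[
-\tfrac12(n-2)!\,\tr(uu')s^{n-1}=2(n-1)!\,\la ue,u'e\ra s^{n-2}.
\]
Multiplication by $s^{n-2}$ is injective on $H^4(\cO_X)$, and the lemma follows.
\end{proof}

\subsection{Classes of degree four}

We put
\[
W=\{y\in H^2(\cE^+)\mid \tr y=0,\ \la y\alpha,\beta\ra=0\text{ for all }\alpha,\beta\in V\}.
\]
By Lemma~\ref{pfaffian}, $y$ lies in $W$ if and only if $\hat y$ annihilates $\sigma^{n-1}s^{n-1}$ and all the classes $\hat\alpha\hat\beta\sigma^{n-2}s^{n-2}$. The span of these classes is stable under every $\ww_e$. So for $y\in W$ there is a class $y^e\in W$ with $\widehat{y^e}=\ww_e\hat y$.

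\begin{lem}\label{ward}
Assume that $n\ge3$. For $y\in W$ and a unit vector $e\in V$, we have
\[
4(n-2)\la ye,ye\ra=\tr(y^2-yy^e)\,s.
\]
\end{lem}

\begin{proof}
The class $\hat y$ has weight zero for the $\mathfrak{sl}_2$-triple of $e$, and $\iota_e^2\hat y=\la ye,e\ra=0$. So it lies in a sum of trivial and adjoint representations. On their weight zero spaces, $\bi_e\iota_e$ acts by $0$ and $1$ respectively, and $\ww_e$ acts by $1$ and $-1$. Hence
\[
\bi_e\,\widehat{ye}=\bi_e\iota_e\hat y=\tfrac12(\hat y-\widehat{y^e}).
\]
The class $s^{n-2}ye\in H^{2n-1}(T)$ pairs to zero with $V$, since $y\in W$. By Serre duality, $s^{n-2}\,\widehat{ye}=0$. Applying the derivation $\bi_e$ to this equality, we get
\[
\tfrac12(\hat y-\widehat{y^e})\,s^{n-2}+(n-2)\,\widehat{ye}\,\hat e\,s^{n-3}=0.
\]
Multiply by $\hat y$ and use Lemma~\ref{pfaffian}(2), together with $\la y\cdot ye,e\ra=\la ye,ye\ra$. We obtain
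\[
-\tfrac14\tr(y^2-yy^e)\,s^{n-2}+(n-2)\la ye,ye\ra s^{n-3}=0.
\]
Multiplication by $s^{n-3}$ is injective on $H^6(\cO_X)$, so this is the assertion.
\end{proof}

\section{Yoneda squares of half-spinors}\label{sec:square}

In this section we assume that $b_2(X)\ge6$, that is, $m\ge4$. We fix orthonormal vectors $e_1,\dots,e_4\in V_\R$, and let $V_0\subset V$ be their complex span.

\subsection{Half-spin planes}

A \emph{half-spin plane} is an irreducible $\Cl^+(V_0)$-submodule $S\subset U$. Such a module has dimension two. The $\Cl(V_0)$-module that it generates is the four-dimensional spin module $S\oplus S'$, with $S'\subset U'$. As usual in dimension four, Clifford multiplication is an isomorphism $V_0\simeq\Hom(S,S')$, under which the quadratic form is a non-zero multiple of the determinant.

\begin{setup}\label{setup}
Let $u_1,u_2$ be a basis of a half-spin plane $S$, and choose a basis $x_1,x_2$ of $S'$. There is a unique basis $\alpha_1,\alpha_2,\beta_1,\beta_2$ of $V_0$ such that
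\begin{equation}\label{table}
u_1\alpha_j=u_2\beta_j=x_j,\qquad u_1\beta_j=u_2\alpha_j=0\qquad(j=1,2).
\end{equation}
After rescaling $x_1$, we may assume that
\begin{equation}\label{det}
(e,e)=2(a_1b_2-a_2b_1)\quad\text{for}\quad e=a_1\alpha_1+a_2\alpha_2+b_1\beta_1+b_2\beta_2.
\end{equation}
We define $\kappa\in\C$ and $P\in H^2(\cE^+)$ by
\[
\la x_1,x_2\ra=\kappa s^2,\qquad P=u_2u_1-u_1u_2.
\]
\end{setup}

\begin{lem}\label{basic}
In Set-up~\ref{setup}, the following statements hold.
\begin{enumerate}
\item We have $\tr P=4(n-1)\kappa s$, and $\la P\alpha,\beta\ra=\kappa(\alpha,\beta)s^2$ for all $\alpha,\beta\in V$.
\item For every unit vector $e\in V_0$, we have $\ww_e(\hat x_1\hat x_2)=\hat u_1\hat u_2$.
\item We have $\la Px_1,x_2\ra=-\frac12\sum_{i=1}^4\la Pe_i,Pe_i\ra$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Lemma~\ref{twopoint} with $\alpha=\alpha_1+\beta_2$ gives $\tr(u_1u_2)=-2(n-1)\kappa s$. By \eqref{signs}, $\tr P=-2\tr(u_1u_2)$, which is the first formula. For arbitrary $\alpha\in V$, the same lemma gives
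\[
\la P\alpha,\alpha\ra=2\la u_1\alpha,u_2\alpha\ra=\kappa(\alpha,\alpha)s^2.
\]
The second formula follows, since $\la P\alpha,\beta\ra$ is symmetric in $\alpha$ and $\beta$.

(2) By \eqref{weyl}, \eqref{table} and \eqref{det},
\[
\ww_e(\hat u_1\hat u_2)=2\,\widehat{u_1e}\,\widehat{u_2e}=(e,e)\,\hat x_1\hat x_2=\hat x_1\hat x_2.
\]
Now apply $\ww_e$ again.

(3) By \eqref{table}, $P\alpha_j=u_2x_j$ and $P\beta_j=-u_1x_j$. These classes have degree three, so \eqref{signs} yields
\[
\la Px_1,x_2\ra=-\la u_1x_1,u_2x_2\ra+\la u_2x_1,u_1x_2\ra
=\la P\beta_1,P\alpha_2\ra-\la P\alpha_1,P\beta_2\ra.
\]
The pairing on $H^3(T)$ is symmetric, and \eqref{det} shows that
\[
\sum_{i=1}^4e_i\otimes e_i=\alpha_1\otimes\beta_2+\beta_2\otimes\alpha_1-\alpha_2\otimes\beta_1-\beta_1\otimes\alpha_2.
\]
This proves (3).
\end{proof}

\subsection{A quartic trace identity}

The following identity is the main point of the paper. Neither $n$ nor $b_2(X)$ appears in it.

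\begin{prop}\label{quartic}
In Set-up~\ref{setup}, we have $\tr(u_1^2u_2^2)=2\kappa^2s^2$.
\end{prop}

\begin{proof}
The trace of a product of four classes of degree one changes sign under a cyclic shift. Expanding $P^2$, we find $\tr P^2=2\tr(u_1^2u_2^2)$. So we must show that
\begin{equation}\label{goal}
\tr P^2=4\kappa^2s^2.
\end{equation}

Suppose first that $n=2$. A general traceless element $\xi$ of a fibre of $\cE^+$ is diagonalizable with eigenvalues $\lambda,\lambda,-\lambda,-\lambda$, so $\xi^2$ is a scalar. By density and polarization, $\xi\xi'+\xi'\xi$ is a scalar for all traceless $\xi,\xi'\in\cE^+$. The classes $u_1,u_2$ have traceless representatives, so $P$ comes from $H^2(\cO_X)$. By Lemma~\ref{basic}(1), $P=\kappa s\cdot\mathrm{id}$, and \eqref{goal} follows.

Assume from now on that $n\ge3$. We first remove from $P$ the part that is determined by Lemma~\ref{basic}(1). Extend $e_1,\dots,e_4$ to an orthonormal basis $e_1,\dots,e_m$ of $V$, and put $Q=\sum_{i=1}^mE_{e_ie_i}\in H^2(\cE^+)$. By \eqref{rankone} and the vanishing of $H^3(\cO_X)$,
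\[
Q\alpha=s\alpha\quad(\alpha\in V),\qquad Qx=0\quad(x\in U'),\qquad \tr Q=-ms,\qquad \tr Q^2=-ms^2.
\]
Also $\tr(y'Q)=0$ for every $y'\in W$. Define $y\in H^2(\cE^+)$ by
\begin{equation}\label{decomp}
P=\kappa Q+\kappa\rho\,(s\cdot\mathrm{id}-Q)+y,\qquad \rho=\frac{4n+m-4}{2n+m}.
\end{equation}
Lemma~\ref{basic}(1) says exactly that $y\in W$. Consequently
\begin{equation}\label{trP}
\tr P^2=\bigl(\rho^2(2n+m)-m\bigr)\kappa^2s^2+\tr y^2
=\bigl(4(n-1)+2(n-2)\rho\bigr)\kappa^2s^2+\tr y^2.
\end{equation}

It remains to compute $\tr y^2$. Let $e\in V_0$ be a unit vector. Since $\ww_e$ is trivial in top degree, Lemma~\ref{basic}(2) gives
\[
\hat y\,\hat x_1\hat x_2\,\sigma^{n-2}s^{n-3}=\widehat{y^e}\,\hat u_1\hat u_2\,\sigma^{n-3}s^{n-2}.
\]
By Lemma~\ref{pfaffian}(2) and (3), this reads
\[
-(n-2)!\,\la yx_1,x_2\ra s^{n-3}=-\tfrac12(n-3)!\,\tr(y^eP)\,s^{n-2}.
\]
We have $\tr(y^eP)=\tr(yy^e)$ by \eqref{decomp}, because $y^e\in W$. Therefore
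\[
2(n-2)\la yx_1,x_2\ra=\tr(yy^e)\,s.
\]
When we add the identity of Lemma~\ref{ward}, the terms $\tr(yy^e)$ cancel:
\[
\tr(y^2)\,s=2(n-2)\bigl(\la yx_1,x_2\ra+2\la ye,ye\ra\bigr).
\]
Averaging over $e=e_1,\dots,e_4$, we obtain
\begin{equation}\label{average}
\tr(y^2)\,s=2(n-2)\Bigl(\la yx_1,x_2\ra+\frac12\sum_{i=1}^4\la ye_i,ye_i\ra\Bigr).
\end{equation}

The expression in parentheses is the combination computed by Lemma~\ref{basic}(3). Indeed, \eqref{decomp} gives $Px_1=\kappa\rho s\,x_1+yx_1$ and $Pe_i=\kappa s\,e_i+ye_i$, so that
\[
\la Px_1,x_2\ra=\rho\kappa^2s^3+\la yx_1,x_2\ra,\qquad
\la Pe_i,Pe_i\ra=\kappa^2s^3+\la ye_i,ye_i\ra.
\]
By Lemma~\ref{basic}(3), the expression in parentheses in \eqref{average} equals $-(\rho+2)\kappa^2s^3$. Since $s^3\ne0$, we conclude that
\[
\tr y^2=-2(n-2)(\rho+2)\kappa^2s^2.
\]
Substituting into \eqref{trP} gives $\tr P^2=\bigl(4(n-1)-4(n-2)\bigr)\kappa^2s^2$, which is \eqref{goal}.
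\end{proof}

\subsection{The Yoneda square}

For a non-zero element $u$ of a half-spin plane, put
\[
B_u=\{\beta\in V_0\mid u\beta=0\}.
\]
By \eqref{table}, this is a plane. In particular $\dim(B_u\wedge B_u)\le1$.

\begin{thm}\label{square}
Let $S\subset U$ be a half-spin plane that is stable under $\jj$. Then $u^2\in B_u\wedge B_u$ for every non-zero $u\in S$.
\end{thm}

\begin{proof}
Since $\jj^2=-1$ on $U$, the classes $u_1=u$ and $u_2=\jj u$ form a basis of $S$. We use Set-up~\ref{setup}, in which $B_u$ is spanned by $\beta_1$ and $\beta_2$. We will show that
\[
c=u_1^2+\kappa\,\beta_1\wedge\beta_2\in H^2(\cE^-)
\]
is zero.

The bilinear form $\la c\alpha,\beta\ra$ on $V_0$ is alternating by \eqref{signs}. We have $c\beta_1=c\beta_2=0$ by \eqref{table} and \eqref{det}. Moreover $(\beta_1\wedge\beta_2)\alpha_1=s\beta_1$, so
\[
\la c\alpha_1,\alpha_2\ra=\la x_1,x_2\ra+\kappa(\beta_1,\alpha_2)s^2=0.
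\]
Thus the form vanishes on $V_0$. By \eqref{rankone}, $\tr(cc')=0$ for all $c'\in V_0\wedge V_0$.

The space $V_0\wedge V_0$ is stable under $\jj$, so $\jj c-u_2^2\in V_0\wedge V_0$. Hence
\[
\tr(c\cdot\jj c)=\tr(c\,u_2^2)=\tr(u_1^2u_2^2)+\kappa\tr\bigl(u_2^2\,(\beta_1\wedge\beta_2)\bigr).
\]
By \eqref{rankone} and \eqref{table}, the last trace equals
\[
-\la u_2^2\beta_1,\beta_2\ra+\la u_2^2\beta_2,\beta_1\ra=-2\la x_1,x_2\ra=-2\kappa s^2.
\]
Proposition~\ref{quartic} now gives $\tr(c\cdot\jj c)=0$, and so $c=0$ by Proposition~\ref{HR}.
\end{proof}

\section{The third cohomology group}\label{sec:main}

We now prove the results announced in the introduction.

\subsection{Bounds for the Betti numbers}

We begin with a non-vanishing statement, to be set against Theorem~\ref{square}.

\begin{lem}\label{nonzero}
Let $u\in U$ be non-zero, and suppose that $u\beta=0$ for some non-zero $\beta\in V$. Then $u^2\ne0$.
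\end{lem}

\begin{proof}
Suppose that $u^2=0$. Put $v=\jj u$ and $c=uv+vu\in H^2(\cE^-)$. Then $v^2=\jj(u^2)=0$, and \eqref{signs} gives
\[
\tr c^2=\tr(uvuv)+\tr(vuvu)=0.
\]
Since $\jj c=-c$, Proposition~\ref{HR} implies that $c=0$.

Put $\alpha=\jj\beta$, so that $v\alpha=0$. After multiplying $\beta$ by $\sqrt{-1}$ if necessary, we may assume that $e=\alpha+\beta\in V_\R$ is non-zero. Then
\[
0=\la c\alpha,\beta\ra=\la vu\alpha,\beta\ra=\la u\alpha,v\beta\ra=\la ue,ve\ra.
\]
By Lemma~\ref{twopoint}, $(e,e)\tr(u\cdot\jj u)\,s=0$. As $(e,e)>0$ and $s^2\ne0$, this contradicts Proposition~\ref{HR}.
\end{proof}

\begin{prop}\label{multone}
Assume that $b_2(X)\ge6$, and let $V_0$ be as in Section~\ref{sec:square}. Each of the two half-spin representations of $\Cl^+(V_0)$ occurs at most once in $U$.
\end{prop}

\begin{proof}
The real algebra $A=\Cl^+(V_0\cap V_\R)$ is isomorphic to $\HH\times\HH$. Its action on $U$ commutes with $\jj$ by Lemma~\ref{clifford}. Let $\Sigma\simeq\C^2$ be one of its two irreducible complex representations. It carries an antilinear map $\jj_0$ that commutes with $A$ and satisfies $\jj_0^2=-1$. The multiplicity space
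\[
M=\Hom_{\Cl^+(V_0)}(\Sigma,U)
\]
therefore has the real structure $f\mapsto\jj\circ f\circ\jj_0^{-1}$. If $f\in M$ is real and non-zero, then $f(\Sigma)$ is a half-spin plane stable under $\jj$.

Fix a non-zero vector $\varepsilon\in\Sigma$. For $f\in M$ and $\beta\in V_0$, we have
\[
\gamma(e_1)\gamma(\beta)f(\varepsilon)=f(e_1\beta\cdot\varepsilon),
\]
where $e_1\beta$ is the product in $\Cl^+(V_0)$. The operator $\gamma(e_1)$ is invertible, and every non-zero $f$ is injective. It follows that the plane $B=B_{f(\varepsilon)}$ does not depend on $f\ne0$.

By Theorem~\ref{square}, the quadratic map $f\mapsto f(\varepsilon)^2$ sends the real points of $M$ into $B\wedge B$. The real points are Zariski dense, so it sends all of $M$ into $B\wedge B$, a space of dimension at most one. If $\dim M\ge2$, there is thus a non-zero $f\in M$ with $f(\varepsilon)^2=0$. But $f(\varepsilon)$ is non-zero and annihilates $B$, which contradicts Lemma~\ref{nonzero}.
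\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By assumption $U\ne0$, so Proposition~\ref{multone} gives $\dim U\in\{2,4\}$. This settles the case $b_2(X)=6$. If $b_2(X)=7$, then $U$ is a module over $\Cl^+(V)\simeq M_4(\C)$, so $\dim U=4$.

Suppose that $b_2(X)\ge8$. Choose orthonormal vectors $e_1,\dots,e_6\in V_\R$, with complex span $V_1$. The operator $\gamma(e_1)\cdots\gamma(e_6)$ on $U$ has square $-1$. Its two eigenspaces are modules over the two factors of $\Cl^+(V_1)\simeq M_4(\C)\times M_4(\C)$. The operator commutes with the antilinear map $\jj$, so $\jj$ exchanges the eigenspaces. Both are therefore non-zero, and $\dim U\ge8$. This is a contradiction.
\end{proof}

\subsection{Highest weights and monodromy in degree three}

On $H^2(X,\C)$, the element $D/2\in\rg$ has eigenvalues $1,-1,0,\dots,0$. On $H^3(X,\C)$, its eigenvalues are $\pm\frac12$. Hence every irreducible $\rg$-submodule of $H^3(X,\C)$ has highest weight $(\frac12,\dots,\frac12,\pm\frac12)$. This is the spinorial structure of \cite{Sol,Voisin} mentioned in the introduction.

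\begin{proof}[Proof of Corollary~\ref{corGKLR}]
The Verbitsky component has $\mu=(n,0,\dots,0)$, and it contains $H^0$ and $H^2$. Let $V_\mu$ be a component that meets $H^3(X,\C)$. It is concentrated in odd degrees, and $H^1(X,\C)=0$. So its lowest degree $2n-2\mu_0$ equals $3$. Its part of lowest degree is an irreducible $\rg$-module of highest weight $(\mu_1,\dots,\mu_{r-1},\pm\mu_r)$. Hence $|\mu_i|=\frac12$ for $i\ge1$, and
\[
\mu_0+\dots+\mu_{r-1}+|\mu_r|=n-\frac32+\frac r2.
\]
By Theorem~\ref{main}, $b_2(X)\le7$. Thus $r\le3$, and the right-hand side is at most $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corMon}]
The Betti numbers are given by Theorem~\ref{main}, after embedding the base field into $\C$. In particular, $H^3$ is the spin representation of $\rg\simeq\mathfrak{so}(7)$. By the comparison isomorphisms of \cite[Section 3]{IIKTZ}, the same is true in the $\ell$-adic and potentially semistable realizations, over an algebraic closure of the coefficient field.

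The operator $N_{\ell,3}$ is the image of $N_{\ell,2}\in\mathfrak{so}(7)$ in this representation. For $\ell=p$, this is \cite[Theorem 6.3]{IIKTZ}. For $\ell\ne p$, it follows from the argument of \cite[Corollaries 4.2 and 4.3]{IIKTZ}. That argument uses the deformation type only through the Mumford--Tate conjecture, which holds for all hyper-Kähler varieties by \cite{IZ}.

There is nothing more to prove in Type I. In Types II and III, the Jordan type of $N_{\ell,2}$ is $(2^2,1^3)$ and $(3,1^4)$ respectively, by \cite[Theorem 5.2]{IIKTZ}. The neutral element of an associated $\mathfrak{sl}_2$-triple is then $(1,1,0)$, respectively $(2,0,0)$, in standard coordinates. On the eight weights $(\pm\frac12,\pm\frac12,\pm\frac12)$, it takes values in $\{-1,0,1\}$. The value $1$ is taken twice in Type II and four times in Type III. This gives the stated Jordan types.
\end{proof}

\end{document}
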